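\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\F{{\mathbb{F}}} \def\N{{\mathbb{N}}} \def\Z{{\mathbb{Z}}}
\def\cR{{\mathcal{R}}} \def\cS{{\mathcal{S}}} \def\cT{{\mathcal{T}}} \def\cU{{\mathcal{U}}}
\def\cc{{\curvearrowright}}
\newcommand\EL{\operatorname{EL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Mat{\operatorname{Mat}}

\begin{document}
\title{Lawless equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no Borel action of a countable group satisfying a law has a universal, or even weakly universal, orbit equivalence relation. This disproves Thomas' conjecture that free Burnside groups of large odd exponent have universal actions. The obstruction is a single ergodic measure-preserving equivalence relation which has no nontrivial homomorphism to any of these orbit relations. By the same method, we show that Borel reducibility between actions of Burnside groups detects divisibility of exponents.
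\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a countable group acting by Borel automorphisms on a standard Borel space $Y$. We write $\cR_G^Y$ for its {\bf orbit equivalence relation}. The action is not assumed to be free. Every equivalence relation in this paper is Borel and has countable classes, so by \cite{FM77} it has the form $\cR_G^Y$ for some $G$ and $Y$.

Suppose $\cR$ and $\cT$ are equivalence relations on $X$ and $Y$. A {\bf homomorphism} from $\cR$ to $\cT$ is a Borel map $f:X\to Y$ such that
$$(x,x')\in \cR ~\Rightarrow~ (f(x),f(x'))\in \cT.$$
It is a {\bf weak reduction} if it is countable-to-one and a {\bf reduction} if the reverse implication also holds. Every reduction is a weak reduction. We write $\cR\le_B\cT$ if a reduction exists. The relation $\cT$ is {\bf universal} if every $\cR$ reduces to it and {\bf weakly universal} if every $\cR$ weakly reduces to it. The group $G$ is {\bf action universal} if $\cR_G^Y$ is universal for some Borel action $G\cc Y$.

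Dougherty, Jackson and Kechris \cite{DJK94} proved that every countable group with a nonabelian free subgroup is action universal. Thomas \cite{Th12} asked whether the converse holds. Using Popa's Cocycle Superrigidity Theorem \cite{Po07}, he showed that $G$ is not action universal if the conjugacy relation on its space of subgroups is essentially free. He also showed that this criterion does not apply to the nonabelian free Burnside groups of large odd exponent, and he conjectured that these groups are action universal \cite[Conjecture 1.5]{Th12}. Marks later proved that a group has a {\em uniformly} universal action only if it has a nonabelian free subgroup \cite[Theorem 3.8]{Ma17}. He noted that Thomas' conjecture is therefore incompatible with his own conjecture that universality always implies uniform universality.

A {\bf law} of $G$ is a nontrivial element $w$ of a free group which evaluates to the identity on every tuple from $G$. We say $G$ {\bf locally satisfies a law} if each of its finitely generated subgroups has a law, which may depend on the subgroup. Call an equivalence relation $\cR$ on a standard probability space $(X,\mu)$ {\bf lawless} if the following holds. Whenever $G$ locally satisfies a law and $f$ is a homomorphism from the restriction of $\cR$ to a conull Borel set into some $\cR_G^Y$, there is a single $G$-orbit containing $f(x)$ for a.e.\ $x$. The main result is:

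\begin{thm}\label{thm:main}
There is a lawless ergodic measure-preserving equivalence relation on a nonatomic standard probability space.
\end{thm}

A countable-to-one map cannot send a conull subset of a nonatomic space into a countable set. So Thomas' conjecture is false:

\begin{cor}\label{cor:main}
If a countable group $G$ locally satisfies a law then no Borel action of $G$ has a weakly universal orbit equivalence relation. In particular, no free Burnside group of any countable rank and any exponent is action universal.
\end{cor}

The proof of Theorem \ref{thm:main} starts from two ideas of Bowen \cite{Bo17}. To show that treeable relations can be large, he prescribes a cocycle arbitrarily on the edges of a treeing and extends it freely. To construct a simple relation, he uses the rigidity of cocycles for an action of a property (T) group. We combine the two. Suppose $f$ is a homomorphism from the orbit relation of $\Gamma\cc X$ to $\cR_G^Y$. Since $G\cc Y$ may have large stabilizers, $f$ need not determine a cocycle on $\Gamma$, and superrigidity theorems do not apply. However, we can always prescribe a cocycle on a free group covering $\Gamma$. We apply property (T) to the subequivalence relation on which this cocycle agrees with some of its translates. The result is that every law of $G$ is inherited, modulo $f$, by the small symmetries of $\Gamma\cc X$ which preserve the orbits. It remains to find an action with so many such symmetries that they obey no law.

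\begin{remark}
Turing equivalence is weakly universal (see \cite{Th09}). So any countable group which generates it has a finitely generated subgroup with no law. Corollary \ref{cor:main} confirms the prediction of Marks' conjecture for groups that locally satisfy a law. It does not decide Thomas' question for the other groups without nonabelian free subgroups.
\end{remark}

The method also distinguishes one law from another. Let $B(r,m)$ be the free Burnside group of rank $r$ and exponent $m$, and let $\cU_m$ be the orbit equivalence relation of the shift action of $B(\infty,m)$ on $[0,1]^{B(\infty,m)}$. If the exponent of $G$ divides $m$ then every $\cR_G^Y$ reduces to $\cU_m$ (see \S\ref{sec:burnside}). In particular, $\cU_m\le_B\cU_{m'}$ whenever $m$ divides $m'$. There is a partial converse:

\begin{thm}\label{thm:exponent}
Let $n$ be a sufficiently large odd integer and let $q,m\ge 1$. If $\cU_{nq}$ weakly reduces to $\cU_m$ then $q$ divides $m$. Consequently, for $q$ and $q'$ coprime to $n$,
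$$\cU_{nq}\le_B\cU_{nq'} \quad\Leftrightarrow\quad q \textrm{ divides } q'.$$
\end{thm}

\begin{remark}
Several ingredients come from earlier work. Small right translations were used as a deformation of profinite actions by Ioana \cite{Io11}. The arguments in \S\ref{sec:uniform} are known proofs of non-approximability; see \cite{Pi07} for property (T) and \cite{GT16} for commuting actions. Kazhdan groups with many finite conjugacy classes, and the central sequences they produce in full groups, are studied in \cite{PV10, Er17}. The group in \S\ref{sec:lawless} is of the type used by Kassabov and Nikolov \cite{KN06}. The new step is the transfer of laws in \S\ref{sec:cocycle} and \S\ref{sec:transfer}.
\end{remark}

{\bf Organization:} The cocycle and its associated subequivalence relation are constructed in \S\ref{sec:cocycle}. Two conditions forcing this subrelation to be large are given in \S\ref{sec:uniform}. These are combined in \S\ref{sec:transfer} into a general transfer theorem, which yields Theorem \ref{thm:main} in \S\ref{sec:lawless} and Theorem \ref{thm:exponent} in \S\ref{sec:burnside}. The last two sections are independent of each other.

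\section{Cocycles without freeness}\label{sec:cocycle}

The following notation is fixed through \S\ref{sec:transfer}. Let $\Gamma$ be a group with a finite generating set $S$, let $\Gamma\cc(X,\mu)$ be a Borel measure-preserving action on a standard probability space and let $\cR=\cR_\Gamma^X$. The free group $F(S)$ acts on $X$ through its quotient $\Gamma$. Let $G\cc Y$ be a Borel action of a countable group and let $f:X\to Y$ be a homomorphism from $\cR$ to $\cR_G^Y$.

\begin{lem}\label{lem:cocycle}
There is a Borel map $c:F(S)\times X\to G$ such that
$$c(vu,x)=c(v,ux)c(u,x), \qquad c(u,x)f(x)=f(ux)$$
for all $u,v\in F(S)$ and $x\in X$.
\end{lem}

\begin{proof}
Enumerate $G$. For $s\in S$ let $c(s,x)$ be the first $g\in G$ with $gf(x)=f(sx)$. The maps $(x,h)\mapsto (sx,c(s,x)h)$ are Borel automorphisms of $X\times G$. They commute with right multiplication by $G$ and preserve the function $(x,h)\mapsto h^{-1}f(x)$. Because $F(S)$ is free, they extend to an action of $F(S)$ with the same two properties. By the first property this action has the form $u(x,h)=(ux,c(u,x)h)$ for a cocycle $c$. The second property says that $c(u,x)f(x)=f(ux)$.
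\end{proof}

We fix such a cocycle $c$. It need not factor through $\Gamma\times X$.

\begin{defn}[Symmetries]
A {\bf symmetry} is a measure-preserving Borel automorphism of $X$ that commutes with every element of $\Gamma$. If $\cS\le\cR$ is a subequivalence relation and $\phi$ is any Borel automorphism of $X$, we set
$$X_\phi(\cS)=\{x\in X:~(x,\phi x)\in\cS\}.$$
\end{defn}

Every free group of finite rank embeds in the free group on two letters $t_1,t_2$. So a group with a law has a law in $t_1,t_2$, and from now on all laws are of this form.

\begin{lem}\label{lem:key}
Let $w=a_1\cdots a_L$, with $a_j\in\{t_1^{\pm1},t_2^{\pm1}\}$, be a law of a subgroup $G_0\le G$. Let $z_1,z_2$ be symmetries. Put $p_0=\mathrm{id}$ and $p_j=p_{j-1}\,a_j(z_1,z_2)$ for $1\le j\le L$. Define $\cS$ to be the set of all pairs $(x,ux)$, with $x\in X$ and $u\in F(S)$, such that
$$c(u,p_0x)=c(u,p_1x)=\cdots=c(u,p_Lx)\in G_0.$$
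Then $\cS$ is a Borel subequivalence relation of $\cR$, and
$$f(w(z_1,z_2)x)=f(x) \quad \textrm{ for every } x\in X_{z_1}(\cS)\cap X_{z_2}(\cS).$$
\end{lem}

\begin{proof}
The set $\cS$ is Borel because $F(S)$ is countable, and it is reflexive because $c(e,x)=e$. Each $p_j$ commutes with $F(S)$. Therefore
$$c(u^{-1},p_jux)=c(u,p_jx)^{-1}, \qquad c(vu,p_jx)=c(v,p_jux)\,c(u,p_jx).$$
These identities show that $\cS$ is symmetric and transitive.

Let $x\in X_{z_1}(\cS)\cap X_{z_2}(\cS)$. For $i=1,2$ there exist $u_i\in F(S)$ and $g_i\in G_0$ such that $u_ix=z_ix$ and $c(u_i,p_jx)=g_i$ for all $0\le j\le L$. Hence
\begin{equation}\label{eq:move}
g_if(p_jx)=f(u_ip_jx)=f(p_ju_ix)=f(p_jz_ix) \qquad (0\le j\le L).
\end{equation}
If $a_j=t_i$ then $p_j=p_{j-1}z_i$, and (\ref{eq:move}) at $j-1$ gives $f(p_jx)=g_if(p_{j-1}x)$. If $a_j=t_i^{-1}$ then $p_{j-1}=p_jz_i$, and (\ref{eq:move}) at $j$ gives $f(p_jx)=g_i^{-1}f(p_{j-1}x)$. In both cases $f(p_jx)=a_j(g_1,g_2)f(p_{j-1}x)$. Since $p_L=w(z_1,z_2)$, we obtain
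$$f(w(z_1,z_2)x)=a_L(g_1,g_2)\cdots a_1(g_1,g_2)f(x)=w(g_1^{-1},g_2^{-1})^{-1}f(x)=f(x).$$
\end{proof}

\section{Uniform generation}\label{sec:uniform}

Lemma \ref{lem:key} is useful only if the sets $X_{z_i}(\cS)$ are large. The words $u_i$ in its proof can be arbitrarily long, so this does not follow directly from knowing that $\cS$ contains most of the edges $(x,sx)$. The next definition names the property that is needed.

\begin{defn}
A set $Z$ of Borel automorphisms of $X$ is {\bf uniformly generated} if for every $\delta>0$ there is an $\epsilon>0$ such that, for every Borel subequivalence relation $\cS\le\cR$,
$$\mu(X_s(\cS))>1-\epsilon \ \textrm{ for all } s\in S \quad\Rightarrow\quad \mu(X_z(\cS))>1-\delta \ \textrm{ for all } z\in Z.$$
\end{defn}

Let $[\cR]$ be the group of all measure-preserving Borel automorphisms of $X$ whose graphs lie in $\cR$.

\begin{lem}\label{lem:T}
If $\Gamma$ has property (T) then $[\cR]$ is uniformly generated.
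\end{lem}

\begin{proof}
Given $\delta>0$, choose $\eta>0$ with $8\eta^2<\delta$. By property (T) there is an $\epsilon>0$ with the following property \cite[Chapter 1]{BHV08}: if $\pi$ is a unitary representation of $\Gamma$ and $\xi$ is a unit vector with $\|\pi(s)\xi-\xi\|^2<2\epsilon$ for all $s\in S$, then there is an invariant vector $\zeta$ with $\|\zeta-\xi\|\le\eta$.

Suppose $\mu(X_s(\cS))>1-\epsilon$ for all $s\in S$. Let $\Omega$ be the set of pairs $(x,C)$ where $x\in X$ and $C$ is an $\cS$-class contained in $\Gamma x$. To put a Borel structure on $\Omega$, enumerate $\Gamma$ and identify $(x,C)$ with $(x,\gamma)$, where $\gamma$ is the first element such that $\gamma x\in C$. Let $\nu$ be the measure on $\Omega$ obtained by integrating the counting measures on the fibers against $\mu$. The action $\gamma(x,C)=(\gamma x,C)$ preserves $\nu$. Let $\pi$ be the resulting representation on $L^2(\Omega,\nu)$ and let $\xi$ be the indicator function of $\{(x,C):~x\in C\}$. Then $\|\xi\|=1$ and
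$$\|\pi(s)\xi-\xi\|^2=2\big(1-\mu(X_s(\cS))\big)<2\epsilon.$$
Let $\zeta$ be as above. There is a $\Gamma$-invariant conull Borel set $X'$ such that $\zeta(\gamma x,C)=\zeta(x,C)$ for all $x\in X'$ and all $\gamma$ and $C$. Put
$$D=\Big\{x\in X':~\sum_C|\zeta(x,C)-\xi(x,C)|^2<1/4\Big\}.$$
By Markov's inequality, $\mu(D)\ge1-4\eta^2$. For $x\in D$, the $\cS$-class of $x$ is the only class $C$ with $|\zeta(x,C)|>1/2$. So any two points of $D$ in the same $\Gamma$-orbit are $\cS$-equivalent. Thus if $z\in[\cR]$ then $X_z(\cS)$ contains $D\cap z^{-1}D$, which has measure at least $1-8\eta^2>1-\delta$.
\end{proof}

\begin{lem}\label{lem:product}
Suppose $\Gamma=H\times H'$ and $S=S_0\cup S_1$, where $S_0$ generates $H$ and $S_1$ generates $H'$. Suppose there is a constant $\kappa>0$ such that
\begin{equation}\label{eq:gap}
\mu(A)(1-\mu(A))\le\kappa\max_{b\in S_1}\mu(A\vartriangle b^{-1}A)
\end{equation}
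for every Borel set $A\subset X$. Then $H$ is uniformly generated.
\end{lem}

\begin{proof}
Given $\delta>0$, choose $\epsilon>0$ with $4\kappa\epsilon<\delta$ and $(8\kappa+1)\epsilon<1$. Write $X_\gamma=X_\gamma(\cS)$ and suppose $\mu(X_s)>1-\epsilon$ for all $s\in S$.

Let $h\in H$ and $b\in S_1$. If $x\in X_b\cap h^{-1}X_b$ then $\cS$ contains $(x,bx)$ and $(hx,hbx)$. For such a point, $x\in X_h$ if and only if $bx\in X_h$. So $\mu(X_h\vartriangle b^{-1}X_h)\le2\epsilon$. By (\ref{eq:gap}), for every $h\in H$,
\begin{equation}\label{eq:dichotomy}
\mu(X_h)\le4\kappa\epsilon \quad\textrm{ or }\quad \mu(X_h)\ge1-4\kappa\epsilon.
\end{equation}
The second alternative holds for $h=e$. Suppose it holds for $h$, and let $s\in S_0\cup S_0^{-1}$. Because $X_{sh}\supset X_h\cap h^{-1}X_s$ and $\mu(X_{s^{-1}})=\mu(X_s)$, we have
$$\mu(X_{sh})\ge1-4\kappa\epsilon-\epsilon>4\kappa\epsilon.$$
So the second alternative in (\ref{eq:dichotomy}) holds for $sh$. By induction on word length it holds for all $h\in H$.
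\end{proof}

\section{Transferring laws}\label{sec:transfer}

In this section $X$ is compact and metrizable, and $K$ is a metrizable profinite group acting continuously on $X$ by symmetries. For a Borel map $\psi$ from $X$ to a standard Borel space, define $\theta_\psi:K\to[0,1]$ by
$$\theta_\psi(z)=\mu(\{x\in X:~\psi(zx)=\psi(x)\}).$$

\begin{lem}\label{lem:theta}
The function $\theta_\psi$ is upper semicontinuous. It is continuous if $\psi$ takes countably many values. Moreover, $\theta_\psi(zz')\ge\theta_\psi(z)+\theta_\psi(z')-1$.
\end{lem}

\begin{proof}
Continuous functions are dense in $L^2(X,\mu)$, so the Koopman representation of $K$ is strongly continuous. Hence $z\mapsto\mu(A\cap z^{-1}A)$ is continuous for every Borel set $A$. If $\psi$ takes countably many values then $\theta_\psi$ is a uniformly convergent sum of such functions, one for each fiber of $\psi$.

In general, choose a refining sequence of finite Borel partitions of the target which separates points. Let $\psi_j(x)$ be the part of the $j$-th partition containing $\psi(x)$. Then $\theta_\psi=\inf_j\theta_{\psi_j}$, so $\theta_\psi$ is upper semicontinuous. The last statement follows by comparing both $\psi(x)$ and $\psi(zz'x)$ with $\psi(z'x)$.
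\end{proof}

\begin{thm}\label{thm:transfer}
Suppose $K$ has a dense subgroup $\Lambda$ which is uniformly generated. Then for every $\delta>0$ there is a finitely generated subgroup $G_0\le G$ with the following property. For each law $w$ of $G_0$ there is an open subgroup $U\le K$ such that
$$\theta_f(w(z_1,z_2))\ge1-\delta \quad\textrm{ for all } z_1,z_2\in U.$$
\end{thm}

\begin{proof}
Let $\epsilon>0$ be the constant given by uniform generation of $\Lambda$ for $\delta/2$. Since $G$ is countable and $S$ is finite, there is a finitely generated $G_0\le G$ with
$$\mu(\{x:~c(s,x)\in G_0\})>1-\epsilon/2 \quad\textrm{ for all } s\in S.$$
Let $w$ be a law of $G_0$, of length $L$. Each map $c(s,\cdot)$ takes countably many values. By Lemma \ref{lem:theta}, and because $K$ is profinite, there is an open subgroup $U\le K$ such that
$$\mu(\{x:~c(s,px)\ne c(s,x)\})<\frac{\epsilon}{2L} \quad\textrm{ for all } s\in S,\ p\in U.$$

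First let $z_1,z_2\in\Lambda\cap U$, and define $p_0,\ldots,p_L$ and $\cS$ as in Lemma \ref{lem:key}. Every $p_j$ lies in $U$. Taking $u=s$ in the definition of $\cS$ shows that
$$\mu(X_s(\cS))>1-\frac{\epsilon}{2}-L\cdot\frac{\epsilon}{2L}=1-\epsilon \quad\textrm{ for all } s\in S.$$
By the choice of $\epsilon$, both $X_{z_1}(\cS)$ and $X_{z_2}(\cS)$ have measure greater than $1-\delta/2$. So Lemma \ref{lem:key} gives $\theta_f(w(z_1,z_2))>1-\delta$.

By Lemma \ref{lem:theta}, the set of pairs $(z_1,z_2)$ with $\theta_f(w(z_1,z_2))\ge1-\delta$ is closed. Since $\Lambda\cap U$ is dense in $U$, this set contains $U\times U$.
\end{proof}

\section{A lawless equivalence relation}\label{sec:lawless}

For a unital ring $R$, let $\EL_3(R)\le\GL_3(R)$ be the group generated by the elementary matrices. We need two results from group theory.

\begin{thm}[Ershov and Jaikin-Zapirain \cite{EJ10}]\label{thm:EJ}
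If $R$ is a finitely generated associative unital ring then $\EL_3(R)$ has property (T).
\end{thm}

\begin{thm}[Larsen, Shalev and Tiep \cite{LST11}]\label{thm:LST}
For every nontrivial word $w$ there is an $N$ such that, in every finite nonabelian simple group of order at least $N$, every element is a product of two values of $w$.
\end{thm}

For a prime $p$, let $M_p=\Mat_p(\Z/2\Z)$. Let $\sigma_p\in M_p$ be the permutation matrix of a $p$-cycle, and let $\pi_p\in M_p$ be the matrix whose only nonzero entry is in position $(1,1)$. Let $R$ be the unital subring of $\prod_pM_p$ generated by $\sigma=(\sigma_p)_p$ and $\pi=(\pi_p)_p$. The group $K_p:=\GL_3(M_p)=\SL_{3p}(\Z/2\Z)$ is finite, nonabelian and simple. Define
$$K=\prod_pK_p, \qquad \Lambda=\bigoplus_pK_p, \qquad \Gamma=\EL_3(R)\le K.$$

\begin{lem}\label{lem:contains}
$\Gamma$ contains $\Lambda$.
\end{lem}

\begin{proof}
The product $\pi_p\sigma_p^j\pi_p$ equals $\pi_p$ if $p$ divides $j$ and is zero otherwise. So for a prime $p$, the element $\pi\sigma^p\pi\in R$ equals $\pi_p$ in coordinate $p$ and vanishes in all other coordinates. Multiplying it on both sides by powers of $\sigma$ produces every matrix unit of $M_p$.

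Think of $K_p$ as a group of $3\times3$ block matrices. By the previous paragraph, $\Gamma$ contains each elementary transvection of $K_p$ whose off-diagonal entry lies outside the diagonal blocks. Every other elementary transvection is a commutator of two of these. Hence $K_p\le\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X=K$ with its Haar probability measure $\mu$, which is nonatomic. Let $\Gamma$ act on $X$ by left translations and let $\cR=\cR_\Gamma^X$. By Lemma \ref{lem:contains}, $\Gamma$ is dense in $K$, so $\cR$ is ergodic. By Theorem \ref{thm:EJ}, $\Gamma$ has property (T). In particular it is finitely generated.

Let $K$ act on $X$ by $z\cdot x=xz^{-1}$. This is a continuous action by symmetries. If $z\in\Lambda$ then
$$z\cdot x=(xz^{-1}x^{-1})x\in\Gamma x,$$
because $\Lambda$ is normal in $K$ and contained in $\Gamma$. So $\Lambda$ acts by elements of $[\cR]$, and it is uniformly generated by Lemma \ref{lem:T}.

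Suppose $G$ locally satisfies a law and $f$ is a homomorphism into $\cR_G^Y$ defined on a conull Borel set. Shrink this set to a $\Gamma$-invariant conull Borel set and redefine $f$ to be constant on the complement. We may thus assume that $f$ is a homomorphism defined on all of $X$.

\medskip
\noindent {\bf Claim 1}. There is an open subgroup $V\le K$ such that $\theta_f\ge1/2$ on $V$.

\begin{proof}[Proof of Claim 1]
Apply Theorem \ref{thm:transfer} with $\delta=1/4$. The resulting finitely generated subgroup $G_0$ has a law $w$. Let $U\le K$ be the corresponding open subgroup. Choose $k$ so large that $V=\prod_{p\ge k}K_p$ is contained in $U$ and Theorem \ref{thm:LST} applies to $w$ and $K_p$ for all $p\ge k$. Applying that theorem in each coordinate, we can write any $z\in V$ as $z'z''$, where $z'$ and $z''$ are values of $w$ on $V$. By Lemma \ref{lem:theta}, $\theta_f(z)\ge3/4+3/4-1=1/2$.
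\end{proof}

\noindent {\bf Claim 2}. The measure $f_*\mu$ has an atom.

\begin{proof}[Proof of Claim 2]
For each $x\in X$ the map $z\mapsto xz^{-1}$ preserves $\mu$. By Fubini's Theorem and Claim 1,
$$\int\mu\big(f^{-1}(f(x))\big)~d\mu(x)=\int_K\theta_f(z)~d\mu(z)\ge\mu(V)/2>0.$$
So some fiber of $f$ has positive measure.
\end{proof}

Let $y$ be an atom of $f_*\mu$. The set $f^{-1}(Gy)$ is $\Gamma$-invariant and has positive measure. By ergodicity it is conull. So $\cR$ is lawless.
\end{proof}

\section{Burnside groups}\label{sec:burnside}

We first justify a statement from the introduction. If the exponent of a countable group $G$ divides $m$ then $G$ is a quotient of $B(\infty,m)$. So any Borel action $G\cc Y$ may be regarded as an action of $B(\infty,m)$. Fix a Borel injection $\iota:Y\to[0,1]$. The map sending $y$ to the function $g\mapsto\iota(g^{-1}y)$ is an equivariant Borel injection into $[0,1]^{B(\infty,m)}$. Thus $\cR_G^Y\le_B\cU_m$.

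The words `sufficiently large' in Theorem \ref{thm:exponent} refer to the next result. Its first part is due to Adian \cite{Ad82} and its second part to Ashmanov and Ol'shanskii \cite{AO85} (see also \cite[\S31]{Ol91}).

\begin{thm}\label{thm:burnside}
For every sufficiently large odd $n$, the group $B(2,n)$ is nonamenable and its Schur multiplier $H_2(B(2,n),\Z)$ is free abelian of countably infinite rank.
\end{thm}

\begin{lem}\label{lem:extension}
Let $n$ be as in Theorem \ref{thm:burnside} and let $q\ge2$. There is a $2$-generated group $H$ of exponent dividing $nq$ with a central subgroup $\Lambda\cong\bigoplus_\N\Z/q\Z$.
\end{lem}

\begin{proof}
Write $B(2,n)=F/N$ with $F$ free of rank $2$. By Hopf's formula, the abelian group $N/[F,N]$ is an extension of a subgroup of $F/[F,F]\cong\Z^2$ by the Schur multiplier. So it is free abelian of countably infinite rank. Let $N'$ be the subgroup generated by $[F,N]$ and the $q$-th powers of the elements of $N$. Put $H=F/N'$ and $\Lambda=N/N'$. Then $\Lambda$ is central and has the required form. If $h\in H$ then $h^n\in\Lambda$, so $h^{nq}=e$.
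\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
The second statement follows from the first, together with the fact that $\cU_m\le_B\cU_{m'}$ when $m$ divides $m'$. For the first statement, suppose $q$ does not divide $m$. In particular $q\ge2$. Take $H$ and $\Lambda$ from Lemma \ref{lem:extension}, and put $H'=B(2,n)$ and $\Gamma=H\times H'$. Let $S=S_0\cup S_1$, where $S_0$ and $S_1$ are finite generating sets of $H$ and $H'$.

Let $\Lambda_j$ be the kernel of the $j$-th coordinate projection $\Lambda\to\Z/q\Z$. Consider the generalized Bernoulli shift of $\Gamma$ on
$$(X,\mu)=([0,1],\mathrm{Leb})^I, \qquad I=\bigsqcup_{j\in\N}\Gamma/\Lambda_j.$$
The exponent of $\Gamma$ divides $nq$, so $\cR_\Gamma^X\le_B\cU_{nq}$. It therefore suffices to show that no homomorphism $f$ from $\cR_\Gamma^X$ to $\cU_m$ is countable-to-one.

Let $K=(\Z/q\Z)^\N$, which contains $\Lambda$ as a dense subgroup. Let $z=(z_j)\in K$ act on $\Gamma/\Lambda_j$ as multiplication by the central element $z_j\in\Z/q\Z=\Lambda/\Lambda_j$. This defines a faithful action of $K$ on $I$ which commutes with $\Gamma$ and extends the action of $\Lambda$. So $K$ acts continuously on $X$ by symmetries. Almost every $x\in X$ is injective as a function on $I$, and the stabilizer in $K$ of any such $x$ is trivial.

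The group $H'$ acts freely on $I$. So its Koopman representation on the mean-zero functions in $L^2(X,\mu)$ is contained in a multiple of the regular representation. Because $H'$ is nonamenable, there is a $\kappa>0$ such that $\|\xi\|^2\le\kappa\max_{b\in S_1}\|\xi\circ b-\xi\|^2$ for every mean-zero $\xi$. Taking $\xi=1_A-\mu(A)$ gives (\ref{eq:gap}). By Lemma \ref{lem:product}, $\Lambda\le H$ is uniformly generated.

The word $t_1^m$ is a law of every subgroup of $B(\infty,m)$. So Theorem \ref{thm:transfer} provides an open subgroup $U\le K$ such that $\theta_f\ge1/2$ on the compact group
$$V=\{z^m:~z\in U\}.$$
Since $q$ does not divide $m$ and $U$ contains all but finitely many of the factors $\Z/q\Z$, the group $V$ is infinite. Hence its Haar probability measure $\lambda$ is nonatomic. By Fubini's Theorem,
$$\int\lambda(\{z\in V:~f(zx)=f(x)\})~d\mu(x)=\int_V\theta_f~d\lambda\ge1/2.$$
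So there is a point $x$ with trivial stabilizer in $K$ such that $f(zx)=f(x)$ for uncountably many $z\in V$. The fiber of $f$ through $x$ is uncountable.
\end{proof}

\begin{remark}
Every $\cU_m$ fails to be weakly universal by Theorem \ref{thm:exponent} alone: take $q=m+1$. So Thomas' conjecture can also be disproved without Theorems \ref{thm:EJ} and \ref{thm:LST}.
\end{remark}

Both main theorems depend on the rigidity in \S\ref{sec:uniform}, and they give no information about treeable relations.

\begin{question}
Is there an $m$ such that every treeable equivalence relation reduces to $\cU_m$?
\end{question}

{\small
\begin{thebibliography}{1000000}

\bibitem[Ad82]{Ad82} Sergei I. Adian, Random walks on free periodic groups. Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), no. 6, 1139--1149.

\bibitem[AO85]{AO85} I. S. Ashmanov and Alexander Yu. Ol'shanskii, Abelian and central extensions of aspherical groups. Izv. Vyssh. Uchebn. Zaved. Mat. (1985), no. 11, 48--60.

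\bibitem[BHV08]{BHV08} Bachir Bekka, Pierre de la Harpe and Alain Valette, Kazhdan's property (T). Cambridge University Press, 2008.

\bibitem[Bo17]{Bo17} Lewis Bowen, Simple and large equivalence relations. Proc. Amer. Math. Soc. 145 (2017).

\bibitem[DJK94]{DJK94} Randall Dougherty, Steve Jackson and Alexander S. Kechris, The structure of hyperfinite Borel equivalence relations. Trans. Amer. Math. Soc. 341 (1994), no. 1, 193--225.

\bibitem[Er17]{Er17} Mikhail Ershov, Kazhdan groups whose FC-radical is not virtually abelian. J. Comb. Algebra 1 (2017), no. 1, 59--62.

\bibitem[EJ10]{EJ10} Mikhail Ershov and Andrei Jaikin-Zapirain, Property (T) for noncommutative universal lattices. Invent. Math. 179 (2010), no. 2, 303--347.

\bibitem[FM77]{FM77} Jacob Feldman and Calvin C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras I. Trans. Amer. Math. Soc. 234 (1977), 289--324.

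\bibitem[GT16]{GT16} Damien Gaboriau and Robin Tucker-Drob, Approximations of standard equivalence relations and Bernoulli percolation at $p_u$. C. R. Math. Acad. Sci. Paris 354 (2016), no. 11, 1114--1118.

\bibitem[Io11]{Io11} Adrian Ioana, Cocycle superrigidity for profinite actions of property (T) groups. Duke Math. J. 157 (2011), no. 2, 337--367.

\bibitem[KN06]{KN06} Martin Kassabov and Nikolay Nikolov, Cartesian products as profinite completions. Int. Math. Res. Not. (2006).

\bibitem[LST11]{LST11} Michael Larsen, Aner Shalev and Pham Huu Tiep, The Waring problem for finite simple groups. Ann. of Math. (2) 174 (2011), no. 3, 1885--1950.

\bibitem[Ma17]{Ma17} Andrew S. Marks, Uniformity, universality, and computability theory. J. Math. Log. 17 (2017), no. 1. arXiv:1606.01976.

\bibitem[Ol91]{Ol91} Alexander Yu. Ol'shanskii, Geometry of defining relations in groups. Kluwer, Dordrecht, 1991.

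\bibitem[Pi07]{Pi07} Mika\"el Pichot, Sur la th\'eorie spectrale des relations d'\'equivalence mesur\'ees. J. Inst. Math. Jussieu 6 (2007), no. 3, 453--500.

\bibitem[Po07]{Po07} Sorin Popa, Cocycle and orbit equivalence superrigidity for malleable actions of w-rigid groups. Invent. Math. 170 (2007), no. 2, 243--295.

\bibitem[PV10]{PV10} Sorin Popa and Stefaan Vaes, On the fundamental group of II$_1$ factors and equivalence relations arising from group actions. Quanta of maths, Clay Math. Proc. 11, Amer. Math. Soc., 2010, 519--541.

\bibitem[Th09]{Th09} Simon Thomas, Martin's conjecture and strong ergodicity. Arch. Math. Logic 48 (2009), no. 8, 749--759.

\bibitem[Th12]{Th12} Simon Thomas, Universal Borel actions of countable groups. Groups Geom. Dyn. 6 (2012), no. 2, 389--407.

\end{thebibliography}
}
\end{document}
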